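\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The one-phase Muskat problem with continuous data]{Viscosity solutions of the one-phase Muskat problem with continuous data of optimal growth}
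\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35D40, 35R35, 35R09, 31B05, 76D27, 76S05}

\begin{abstract}
We study viscosity solutions of the one-phase Muskat problem, in every dimension, for initial graphs that are only continuous. A global solution exists if $\int f_0^+(1+|x|)^{-d-1}dx<\infty$, and this growth condition is optimal. The solution is unique, with no restriction on its growth, unless the initial pressure vanishes identically. In that case uniqueness can fail, even for smooth integrable data, and we classify the solutions. For uniformly continuous data we determine exactly when a solution exists, and it is always unique. Every viscosity solution is classical, and analytic in space, wherever it is not in free fall. For bounded data it coincides with the variational solution of Alazard and Koch, and we prove their conjecture on the time after which the surface is analytic.
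\end{abstract}

\maketitle

\section{Introduction}

This paper extends the well-posedness theory for viscosity solutions of the one-phase Muskat problem from bounded, uniformly continuous data to continuous data of optimal growth. The problem models a fluid in a porous medium, which has a free upper surface and moves under gravity according to Darcy's law.

Let $d\ge1$ and $N=d+1$, and write points of $\R^N$ as $X=(x,y)\in\R^d\times\R$. A function $f:\R^d\to\R$ determines the fluid region $D_f=\{y<f(x)\}$ and its surface $\Gamma_f=\{y=f(x)\}$. When $f$ is bounded and Lipschitz, the pressure $W_f$ is the harmonic function in $D_f$ which vanishes on $\Gamma_f$ and for which $W_f+y$ is bounded. With $\nu$ the inward unit normal, set
\begin{equation}\label{eq:H}
H(f,x)=\sqrt{1+|\nabla f(x)|^2}\;\partial_\nu W_f(x,f(x)),\qquad M(f,x)=H(f,x)-1.
\end{equation}
Thus $M(f)=-G(f)f$, where $G(f)$ is the Dirichlet-to-Neumann operator. The one-phase Muskat problem is
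\begin{equation}\label{eq:Muskat}
\partial_tf=M(f)\ \text{ in }\R^d\times(0,T),\qquad f(\cdot,0)=f_0 .
\end{equation}
Schwab, Tu and Turanova \cite{STT} proved that \eqref{eq:Muskat} has a unique viscosity solution when $f_0$ is bounded and uniformly continuous, and that the solution keeps the modulus of continuity of $f_0$.

For a general continuous $f$ we define the pressure by Perron's method (Definition \ref{def:W}). This amounts to setting
\begin{equation}\label{eq:trunc}
W_f=\lim_{k\to\infty}\lim_{j\to\infty}W_{(f\wedge k)\vee(-j)} .
\end{equation}
In $D_f$ this function is positive and harmonic, or identically $0$, or identically $+\infty$. If $W_{f_0}\equiv0$, then the \emph{free fall} $f_0-t$ solves \eqref{eq:Muskat}. Viscosity solutions are continuous functions on $\R^d\times[0,T)$, with \emph{no growth restriction} (Definition \ref{def:visc}). We call a solution \emph{undelayed} if $W_{f(\cdot,t)}\not\equiv0$ for all $t>0$. Our results are stated in terms of the integrals
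\[
\I^\pm(f)=\int_{\R^d}\frac{f^\pm(x)}{(1+|x|)^{d+1}}\,dx .
\]

\begin{theorem}\label{thm:main}
Let $f_0\in C(\R^d)$.
\begin{enumerate}[(i)]
\item If $\I^+(f_0)<\infty$, then \eqref{eq:Muskat} has a viscosity solution with $T=\infty$.
\item If $W_{f_0}\not\equiv0$, in particular if $f_0$ is bounded below, then for every $T$ there is at most one viscosity solution.
\item In general, two undelayed solutions agree as long as both exist. Every solution other than $f_0-t$ has the form
\[
\bar f\big(x,(t-\theta)_+\big)-\min\{t,\theta\},\qquad \theta\ge0,\quad \bar f\text{ undelayed}.
\]
There is a nonpositive $f_0\in C^\infty(\R^d)\cap L^1(\R^d)$ for which each $\theta\ge0$ gives a different global solution.
\item Every viscosity solution keeps every modulus of continuity of $f_0$.
\end{enumerate}
\end{theorem}

For uniformly continuous data the answer is complete.

\begin{theorem}\label{thm:UC}
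Let $f_0$ be uniformly continuous on $\R^d$.
\begin{enumerate}[(i)]
\item If $\I^-(f_0)<\infty$ and $\I^+(f_0)<\infty$, then \eqref{eq:Muskat} has exactly one viscosity solution, and it is global.
\item If $\I^-(f_0)<\infty$ and $\I^+(f_0)=\infty$, then there is no viscosity solution for any $T>0$.
\item If $\I^-(f_0)=\infty$, then the only viscosity solution is $f_0-t$.
\end{enumerate}
\end{theorem}

For example, $f_0=(1+|x|)\log^{-\beta}(2+|x|)$ gives a solution if and only if $\beta>1$. The third theorem concerns regularity and the other notions of solution.

\begin{theorem}\label{thm:reg}
Let $f$ be any viscosity solution of \eqref{eq:Muskat}.
\begin{enumerate}[(i)]
\item We have $f\ge f_0-t$. On the open set $\{f>f_0-t\}$, the function $f$ is $C^1$, is real analytic in $x$, and satisfies \eqref{eq:Muskat} classically. This set contains every $(x,t)$ with $t>\osc f_0$.
\item If $f_0$ is bounded, then $f$ is the solution given by the semi-flow of Alazard and Koch \cite{AK}.
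\item If $f_0$ is Lipschitz, then $M(f)$ is defined a.e., belongs to $L^\infty_\loc([0,T);L^2_\loc(\R^d))$, and equals $\partial_tf$.
\end{enumerate}
\end{theorem}

\begin{rem}\label{rem:compare}
We compare these statements with the closest earlier results, and indicate their limits.
\begin{itemize}
\item For bounded functions our definition of solution is equivalent to that of \cite{STT}, by Theorem \ref{thm:equiv}. So Theorem \ref{thm:main} contains \cite[Theorem 1.1]{STT}, and removes both of its hypotheses on the data. Our proof does not use that result.
\item The semi-flow of \cite{AK} is built from an obstacle problem and acts on bounded lower semicontinuous functions. Whether it produces viscosity solutions was left open in \cite{STT}, and Theorem \ref{thm:reg}(ii) answers this. It is shown in \cite{AK} that a surface starting in a strip of width $2C$ is analytic after time $\kappa C$, for some constant $\kappa$, and it is conjectured there that $\kappa=2$ suffices. Theorem \ref{thm:reg}(i) gives this for graphs, and Corollary \ref{cor:kappa} gives it for general domains.
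\item Dong, Gancedo and Nguyen \cite{DGN1,DGN2} obtained strong solutions for periodic Lipschitz data when $d=1,2$. Theorem \ref{thm:reg}(iii) holds for every $d$ and needs no periodicity.
\item For data that are not uniformly continuous, we do not have an explicit condition that is both necessary and sufficient for existence. Proposition \ref{prop:exact} gives an implicit one for data bounded below. Also, when $\I^+(f_0)=\I^-(f_0)=\infty$, as for a tilted plane, Theorem \ref{thm:UC}(iii) depends on the order of the limits in \eqref{eq:trunc}.
\end{itemize}
\end{rem}

\subsection{Method of proof}
As in \cite{STT,AK}, we work with $g=f+t$, which solves the Hele-Shaw equation
\begin{equation}\label{eq:HS}
\partial_tg=H(g),\qquad g(\cdot,0)=g_0:=f_0 .
\end{equation}
Without control at infinity we cannot compare two solutions by making them touch. We prove instead, by a local argument, that $g$ is a viscosity solution exactly when its Baiocchi transform $u(t)=\int_0^tW_{g(\cdot,\tau)}\,d\tau$ solves an obstacle problem. For two solutions, $(u_1-u_2)_+$ is then subharmonic. It vanishes because $W_f$ is the least superharmonic majorant of any smaller nonzero pressure. This minimality takes the place of a growth assumption.

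For existence we truncate the data and bound the truncated solutions by Carleman's differential inequality. The growth of $u$ is controlled by the volume of fluid above $\{y=0\}$, and that volume is in turn controlled by $u$. The resulting loop closes at large scales when $\I^+(f_0)<\infty$. Continuity and analyticity of the surface come from the monotonicity of $u$ in $y$, through an argument that Alt \cite{Alt} introduced for the dam problem.

\subsection{Outline of the paper}
Section \ref{sec:not} fixes notation, and Section \ref{sec:W} studies the pressure. Section \ref{sec:visc} proves the equivalence of viscosity solutions and weak solutions. Section \ref{sec:main} treats comparison, existence and regularity, and ends with the proofs of the three theorems. Section \ref{sec:further} has two complements. The classical results that we quote are stated in the Appendix.

\subsection{Literature and earlier results}

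\subsubsection{The Hele-Shaw problem}
The obstacle formulation, which uses the transform of Baiocchi and Duvaut, is due to Elliott and Janovsk\'y \cite{EJ}. Kim \cite{Kim} introduced viscosity solutions of the free boundary problem, and Kim and Mellet \cite{KM} related the two notions for the injection problem. The description of graphs by a nonlocal parabolic equation comes from \cite{CGS}. Regularization of surfaces with small Lipschitz constant is studied in \cite{CJK,Zhang}. Acute corners can persist for a positive time \cite{KLV,APW,AK}, so the free fall set cannot be removed from Theorem \ref{thm:reg}(i). For the singularities of flows that are not graphs, see \cite{CKM}.

\subsubsection{The one-phase Muskat problem}
Local well-posedness in Sobolev spaces is proved in \cite{AMS,NP}. The global results are those in Remark \ref{rem:compare}. Recent work extends the viscosity theory to drift and source terms \cite{Zhang,STT2} and to point injection \cite{Liang}. We know of no earlier global theory for large unbounded data. The linearization of \eqref{eq:Muskat} is the half-heat equation, whose optimal class of data is defined by the weight in $\I^\pm$; see \cite{BSV}.

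\subsubsection{Potential theory}
The differential inequality in Lemma \ref{lem:carleman} is classical \cite{FH,ACF}. Proposition \ref{prop:burdzy} is a version at infinity of Burdzy's theorem on angular derivatives \cite{Bur,Gar}, and its first part is the Beurling--Dahlberg--Maz'ya criterion for minimal thinness. Lemma \ref{lem:min} also belongs to the theory of minimal thinness \cite[Chapter 9]{AG}. We include direct proofs.

\section{Notation}\label{sec:not}

\begin{itemize}
\item $e=(0,1)$ is the vertical unit vector, $\br X=1+|X|$, and $\ell_k(X)=(k-y)_+$.
\item $\chi_E$ is the indicator function of $E$, and $\sigma$ is surface measure. We write $g(t)$ for $g(\cdot,t)$.
\item ``Above $\Gamma_f$'' means in the open set $\{y>f(x)\}$.
\item At a point $X_0$ of a graph with inward normal $\nu$, we put $s=s(X)=(X-X_0)\cdot\nu$.
\item The normal velocity of a function $\phi(x,t)$ is $V_\phi=\partial_t\phi/\sqrt{1+|\nabla\phi|^2}$.
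\item For an open set $A$, we say that $u$ solves $(P_A)$ if $u\ge0$ and $\Delta u=\chi_{\{u>0\}\setminus A}$.
\item (A1)--(A7) are the statements in the Appendix.
\end{itemize}

\section{The pressure and its properties}\label{sec:W}

In this section all functions $f$ are continuous on $\R^d$.

\subsection{The basic properties}

\begin{definition}\label{def:W}
Let $\F_f$ be the set of subharmonic functions $w:\R^N\to[0,\infty)$ whose closed support lies in $D_f$ and which satisfy $w\le\ell_k$ for some $k$. The pressure $W_f$ is the upper semicontinuous envelope of $\sup_{w\in\F_f}w$.
\end{definition}

\begin{proposition}\label{prop:basic}
\begin{enumerate}[(i)]
\item $W_f$ is nondecreasing in $f$ and nonincreasing in $y$. Translating $D_f$ translates $W_f$. In $D_f$ we have $W_f=\lim_kW_{f\wedge k}$.
\item Either $W_f\equiv\infty$ in $D_f$, or $W_f$ is subharmonic in $\R^N$, harmonic in $D_f$, and zero above $\Gamma_f$. In the second case we write $W_f<\infty$.
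\item If $w$ is subharmonic, $0\le w\le\ell_k$, and $w=0$ above $\Gamma_f$, then $w\le W_f$. If $f\le k$, then $W_f\le\ell_k$.
\item For bounded Lipschitz $f$, $W_f$ is the function defined in the introduction. For every $f$, \eqref{eq:trunc} holds in $D_f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from the definition, since $\F_f$ is invariant under $w\mapsto w(\cdot+ce)$ for $c>0$.

The family $\F_f$ is closed under maxima, and under harmonic lifting in balls compactly contained in $D_f$. So its supremum is harmonic or identically infinite in $D_f$. In the first case, monotonicity in $y$ makes it locally bounded in $\R^N$. This gives (ii).

In (iii), $w(\cdot+\ep e)\in\F_f$, so $w(X)\le W_f(X-\ep e)$, and we let $\ep\to0$. The second claim follows from (A1), applied to $w-\ell_k$ in $\{y<k\}$ for $w\in\F_f$.

For (iv), let $\tilde W$ be the classical solution, extended by zero. Then $\tilde W\le W_f$ by (iii). For $w\in\F_f$, the function $(w-\tilde W)_+$ is bounded, subharmonic, and zero for large $y$, so it vanishes by (A1). Finally, if $f$ is bounded above, then $\lim_jW_{f\vee(-j)}$ is at least $W_f$ and satisfies the hypotheses of (iii). With (i), this gives \eqref{eq:trunc}.
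\end{proof}

Suppose $f$ is $C^{1,\gamma}$ near $x$. If $W_f<\infty$, then by (A3) and boundary Schauder estimates $W_f$ vanishes on $\Gamma_f$ and is $C^1$ up to $\Gamma_f$ near $(x,f(x))$. So \eqref{eq:H} defines $H(f,x)\ge0$. If $W_f\equiv\infty$ in $D_f$, we set $H(f,x)=+\infty$.

\subsection{Minimality}
The next lemma is the source of all our uniqueness statements.

\begin{lemma}\label{lem:min}
Suppose $W_{f_2}\not\equiv0$.
\begin{enumerate}[(i)]
\item If $p$ is superharmonic in $D_{f_1}$ and $p\ge\min\{W_{f_1},W_{f_2}\}$ there, then $p\ge W_{f_1}$ in $D_{f_1}$.
\item If $W_{f_1}<\infty$ and $z$ is subharmonic in $\R^N$ with $0\le z\le(W_{f_1}-W_{f_2})_+$, then $z\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in\F_{f_1}$. Take $k$ so large that $w\le\ell_k$ and $h:=W_{f_2\wedge k}\not\equiv0$. The least harmonic majorant of $h$ in $\{y<k\}$ lies between $0$ and $\ell_k$. By reflection and Liouville's theorem it equals $c\ell_k$, with $0<c\le1$. Proposition \ref{prop:basic}(iii) gives $h/c\le h$, so $c=1$.

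The function $v=(w-p)_+$, extended by zero outside $D_{f_1}$, is subharmonic in $\R^N$, and
\[
v\le(w-h)_+\le\ell_k-h .
\]
So $\ell_k-v$ is a superharmonic majorant of $h$ in $\{y<k\}$. It is therefore at least $\ell_k$, and $v=0$. This proves (i).

For (ii), apply (i) to $p=W_{f_1}-z$. We get $z=0$ off $\Gamma_{f_1}$, and hence everywhere.
\end{proof}

\begin{corollary}[Stability]\label{cor:stab}
Let $f_n\to f$ locally uniformly, with $\underline f\le f_n\le\overline f$, where $W_{\underline f}\not\equiv0$ and $W_{\overline f}<\infty$. Then $W_{f_n}\to W_f$ in $L^1_\loc(\R^N)$ and locally uniformly in $D_f$.
\end{corollary}

\begin{proof}
Let $w$ be a subsequential limit, as in (A2). It is subharmonic, harmonic in $D_f$, and zero above $\Gamma_f$, and $W_{\underline f}\le w\le W_{\overline f}$. Lemma \ref{lem:min}(i) gives $w\ge W_f$ in $D_f$. For $\ep>0$, the function $(w(\cdot+\ep e)-W_f)_+$ is subharmonic and at most $(W_{\overline f}-W_f)_+$. It vanishes by Lemma \ref{lem:min}(ii). Hence $w=W_f$.
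\end{proof}

\subsection{Growth at infinity}

\begin{lemma}\label{lem:carleman}
Let $v\ge0$ be subharmonic in $\R^N$, with $\Delta v$ locally bounded. Put
\[
m(r)=\int_{\Sph^{N-1}}v(r\theta)^2\,d\theta,\qquad F(r)=rm'(r)+(N-2)m(r).
\]
Let $S(r)$ be the fraction of $\partial B_r$ on which $v>0$, and let $0\le\alpha(r)\le2(1-S(r))$. Then $m$ and $F$ are nonnegative and nondecreasing, $F(r)\le Cm(2r)$, and for a.e.\ $r$,
\begin{equation}\label{eq:carleman}
rF'\ge2\alpha F,\qquad rF'\ge2\alpha^2m .
\end{equation}
\end{lemma}

\begin{proof}
Since $v^2$ is subharmonic, $m'\ge0$. Using $\Delta(v^2)\ge2|\nabla v|^2$ and (A6),
\[
rF'=r^2\int_{\Sph^{N-1}}\Delta(v^2)\ge2\int_{\Sph^{N-1}}\big(r^2v_r^2+|\nabla_\theta v|^2\big)\ge2\int_{\Sph^{N-1}}r^2v_r^2+2\alpha(\alpha+N-2)m .
\]
This gives the second inequality in \eqref{eq:carleman}. The first follows from $r^2v_r^2+\alpha^2v^2\ge2\alpha rvv_r$. Finally, $F(r)\log2\le\int_r^{2r}F(\rho)\,d\rho/\rho\le Cm(2r)$.
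\end{proof}

\begin{proposition}\label{prop:burdzy}
Let $f$ be uniformly continuous.
\begin{enumerate}[(i)]
\item $W_f\not\equiv0$ if and only if $\I^-(f)<\infty$.
\item If $W_f\not\equiv0$ and $W_f<\infty$, then $\I^+(f)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
None of these properties changes when a bounded function is added to $f$. So we may assume that $f$ is $L$-Lipschitz, with $L\ge1$. When $W_f\not\equiv0$, we may also assume that $h:=W_{f\wedge0}\not\equiv0$.

(i) Suppose $\I^-(f)<\infty$, and let $p_\tau$ be the Poisson kernel of the half-space at depth $\tau$. If $0<\tau\le f^-(x)$, then $f^-\ge\tau/2$ within distance $\tau/(2L)$ of $x$. Hence $p_\tau*f^-(x)\ge c\tau$, with $c=c(d,L)>0$. Define
\[
w(x,-\tau)=\big(\tau-c^{-1}p_\tau*f^-(x)\big)_+\quad(\tau>0),\qquad w=0\ \text{ for }y\ge0 .
\]
Then $w$ is subharmonic, $0\le w\le\ell_0$, and $w=0$ above $\Gamma_f$. By dominated convergence, $p_\tau*f^-(0)=o(\tau)$ as $\tau\to\infty$. So $w\not\equiv0$, and $W_f\ge w$.

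Conversely, suppose $h\not\equiv0$. Mollify $h(\cdot+(L+1)e)$ at scale $1$. This gives a smooth subharmonic $v\not\equiv0$ with $0\le v\le\ell_0$ that vanishes above $\Gamma_{f\wedge0}$. Let $\beta(r)$ be the fraction of $\partial B_r$ lying in $\{f<y<0\}$. Lemma \ref{lem:carleman} applies with $\alpha=1+2\beta$. Here $F(r)\le Cr^2$, and $F(r_0)>0$ for some $r_0$, since $m(0)=0$ and $m\not\equiv0$. So \eqref{eq:carleman} forces $\int_{r_0}^\infty\beta(r)\,dr/r<\infty$, that is,
\[
\int_{\{f<y<0\}}\br X^{-N}dX<\infty .
\]
Since $f^-\le C\br x$, this gives $\I^-(f)<\infty$.

(ii) Suppose $f(x)>0$, and let $\rho=f(x)/(2L)$. Then $B_\rho((x,0))\subset D_f$. For $|y|<\rho/2$, Harnack's inequality gives $h\le W_f\le CW_f(x,y)$ on $B_{\rho/2}((x,0))$. Since $h=0$ on $\{y\ge0\}$, (A3) yields $h(x,y)\le C|y|\,W_f(x,y)/\rho$. So there is $\vartheta=\vartheta(d,L)>0$ such that $2h\le W_f$ on $\{-\vartheta f^+<y<0\}$.

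Now put $z=(2h-W_f)_+$. It is subharmonic, $z\le h\le\ell_0$, and $z$ vanishes above the graph of the Lipschitz function $\tilde f=-f^--\vartheta f^+$. If $z\equiv0$, then Lemma \ref{lem:min}(i) would give $W_f/2\ge W_f$ in $D_f$, which is false. Hence $W_{\tilde f}\ge z\not\equiv0$, and part (i) gives $\I^-(\tilde f)<\infty$.
\end{proof}

\subsection{Pointwise behavior on Lipschitz graphs}

\begin{lemma}\label{lem:blowup}
Let $\Gamma$ be a Lipschitz graph over a ball of $\R^d$. Let $P\ge0$ be subharmonic near $\Gamma$ and zero above $\Gamma$. Let $a$ be the density of the absolutely continuous part of $\Delta P$ with respect to $\sigma$ on $\Gamma$. Then, for $\sigma$-a.e.\ $X_0\in\Gamma$,
\[
P(X)\le a(X_0)s_++o(|X-X_0|).
\]
If $P$ is harmonic below $\Gamma$, then $P(X)=a(X_0)s_++o(|X-X_0|)$ for $\sigma$-a.e.\ $X_0$.
\end{lemma}

\begin{proof}
Let $P_r(X)=P(X_0+rX)/r$. For $\sigma$-a.e.\ $X_0$, the graph has a tangent plane at $X_0$. By the Lebesgue--Besicovitch theorem we may also assume that $\Delta P_r$ converges weakly to $a(X_0)$ times surface measure on $\nu^\perp$.

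By (A3), $P(X_0)=0$. Jensen's formula then bounds the mean of $P$ on $\partial B_r(X_0)$ by $Cr$, so $P_r$ is precompact in $L^1_\loc$. If $P_0$ is a limit, then $P_0-a(X_0)(X\cdot\nu)_+$ is harmonic in $\R^N$ and vanishes on a half-space. So it is zero. The upper bound now follows from (A2). If $P$ is harmonic below $\Gamma$, the convergence is locally uniform in $\{X\cdot\nu>0\}$. Together with $P\ge0$, this gives the lower bound.
\end{proof}

\section{Viscosity solutions and weak solutions}\label{sec:visc}

\subsection{Definitions}

\begin{definition}\label{def:visc}
A \emph{test function} at $(x_0,t_0)\in\R^d\times(0,T)$ is a function $\phi\in C(\R^d\times J)$, where $J\ni t_0$ is an open interval, such that $\phi$ is $C^1$ near $(x_0,t_0)$ and $\phi(t_0)$ is $C^{1,\gamma}$ near $x_0$ for some $\gamma>0$.

A function $g\in C(\R^d\times[0,T))$ with $g(0)=g_0$ is a \emph{viscosity solution} of \eqref{eq:HS} if the following holds for every test function with $\phi(x_0,t_0)=g(x_0,t_0)$:
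\begin{align*}
\phi\ge g\ \text{ on }\R^d\times J\quad&\Longrightarrow\quad\partial_t\phi(x_0,t_0)\le H(\phi(t_0),x_0),\\
\phi\le g\ \text{ on }\R^d\times J\quad&\Longrightarrow\quad\partial_t\phi(x_0,t_0)\ge H(\phi(t_0),x_0).
\end{align*}
Viscosity solutions of \eqref{eq:Muskat} are defined in the same way, with $M$ in place of $H$.
\end{definition}

Since $H$ is unchanged by adding constants, $f$ solves \eqref{eq:Muskat} if and only if $f+t$ solves \eqref{eq:HS}. The definition in \cite{STT} has the same form, but there the solution is bounded and the test functions are bounded and globally Lipschitz in $x$.

\begin{definition}\label{def:weak}
A function $g\in C(\R^d\times[0,T))$ with $g(0)=g_0$ is a \emph{weak solution} of \eqref{eq:HS} if it is nondecreasing in $t$, if $W_{g(t)}<\infty$ for all $t$, and if
\begin{equation}\label{eq:weak}
u(t):=\int_0^tW_{g(\tau)}\,d\tau\qquad\text{satisfies}\qquad\Delta u(t)=\chi_{D_{g(t)}\setminus D_{g_0}}\ \text{ in }\R^N .
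\end{equation}
\end{definition}

For a weak solution, $u(t)$ is subharmonic with bounded Laplacian, so it is $C^1$. For each $t$ there are two cases. If $W_{g(\tau)}\equiv0$ for all $\tau<t$, then $u(t)\equiv0$ and $g(t)=g_0$. Otherwise $\{u(t)>0\}=D_{g(t)}$. In both cases, with $A=D_{g_0}$,
\begin{equation}\label{eq:obst}
u(t)\text{ solves }(P_A),\qquad\partial_yu(t)\le0,\qquad D_{g(t)}=A\cup\{u(t)>0\}.
\end{equation}

\begin{theorem}\label{thm:equiv}
For $g\in C(\R^d\times[0,T))$, the following are equivalent:
\begin{enumerate}[(a)]
\item $g$ is a viscosity solution;
\item $g$ is a weak solution.
\end{enumerate}
If $g$ is bounded, they are also equivalent to:
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item the inequalities of Definition \ref{def:visc} hold for smooth $\phi$ that are constant for large $|x|$.
\end{enumerate}
\end{theorem}

The test functions of \cite{STT} include those in (c) and are included in ours. So the two definitions agree for bounded functions. It is clear that (a) implies (c), and the next two subsections prove the remaining implications.

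\subsection{Viscosity solutions are weak solutions}

\begin{proof}[Proof that (a) or (c) implies (b)]
We divide the proof into steps.

\step{1} Extension of local test functions.

Let $\phi$ be smooth near $(x_0,t_0)$ and touch $g$ there, locally, from one side. After adding a quartic term we may assume that the contact is strict. Let $\eta_n$ be smooth cutoffs, equal to $1$ near $(x_0,t_0)$, whose supports shrink to that point. Put
\[
\phi_n=\psi_n+\eta_n(\phi-\psi_n).
\]
In case (a) we take $\psi_n=g$. In case (c) we take $\psi_n$ smooth, uniformly bounded, constant for large $|x|$, on the same side of $g$ as $\phi$, and converging to $g$ locally uniformly. By strict contact, we can take $\psi_n$ so close to $g$ that $\phi_n$ lies between $g$ and $\phi$ in a fixed neighborhood of $(x_0,t_0)$.

In both cases $\phi_n$ is an admissible test function and equals $\phi$ near $(x_0,t_0)$. If $W_{g(t_0)}<\infty$, then
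\begin{equation}\label{eq:phin}
W_{\phi_n(t_0)}\to W_{g(t_0)}\quad\text{in }L^1_\loc .
\end{equation}
In case (c), this is Corollary \ref{cor:stab}. In case (a), $\phi_n\to g$ uniformly, so $W_{\phi_n(t_0)}$ lies between two small vertical translates of $W_{g(t_0)}$. For the same reason, $W_{\phi_n(t_0)}$ is infinite if $W_{g(t_0)}$ is.

\step{2} $g$ is nondecreasing in $t$, and $W_{g(t)}<\infty$.

Since $H\ge0$, Step 1 shows that $\partial_t\phi\ge0$ whenever a smooth $\phi$ touches $g$ locally from below. Suppose $g(x_1,t_2)<g(x_1,t_1)$ with $0<t_1<t_2<t_3<T$. For large $K$ and small $\delta$, the function $g+K|x-x_1|^2+\delta/(t_3-t)$ has an interior minimum in $\{|x-x_1|\le1\}\times[t_1,t_3)$. This produces such a $\phi$ with $\partial_t\phi<0$, a contradiction.

In case (c), the pressure is finite because $g$ is bounded. In case (a), suppose $W_{g(t_1)}$ is infinite. A steep paraboloid touches $g$ locally from below at some $(x_0,t_0)$ with $t_0>t_1$. Then $H(\phi_n(t_0),x_0)=+\infty$, which contradicts Definition \ref{def:visc}.

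\step{3} A pointwise inequality.

Let $\phi$ be as in Step 1, $X_0=(x_0,g(x_0,t_0))$, $V=V_\phi(x_0,t_0)$, and $a\ge0$. We claim:
\begin{align}
\text{if $\phi\ge g$ and }W_{g(t_0)}\le as_++o(|X-X_0|),&\quad\text{then }V\le a;\label{eq:ptsub}\\
\text{if $\phi\le g$ and }W_{g(t_0)}\ge as_+-o(|X-X_0|),&\quad\text{then }V\ge a.\label{eq:ptsuper}
\end{align}
Let $\Omega_r=D_{\phi(t_0)}\cap B_r(X_0)$. By Hopf's lemma there is a positive harmonic function $b$ in some $\Omega_{r_0}$ that vanishes on $\Gamma_{\phi(t_0)}$ and has $\nabla b(X_0)=\nu$. Thus $b=s_++o(|X-X_0|)$. Fix $\delta>0$, take $r$ small, and then take $n$ large.

In the situation of \eqref{eq:ptsub}, let $z=W_{\phi_n(t_0)}-ab$. Then $z\le\delta r$ in $\Omega_r$, by \eqref{eq:phin} and (A2). In the situation of \eqref{eq:ptsuper}, let $z=ab-W_{\phi_n(t_0)}$. Again $z\le\delta r$ in $\Omega_r$, because $b$ is small near $\Gamma_{\phi(t_0)}$ and the convergence in \eqref{eq:phin} is uniform on the rest of $\Omega_r$.

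Since $\phi_n$ lies between $g$ and $\phi$, in both cases $z$ is subharmonic in $\Omega_r$ and $\limsup z\le0$ on $\Gamma_{\phi(t_0)}$. So (A3) gives $\partial_\nu z(X_0)\le C\delta$, with $C$ independent of $\delta$. The viscosity inequality for $\phi_n$ now gives $V\le a+C\delta$ in the first case and $V\ge a-C\delta$ in the second. This proves the claim.

\step{4} The sup convolution.

We use the regularization of \cite{Jen}, together with a matching regularization of the pressure. Fix an interval $J\Subset(0,T)$, a ball $Q'\subset\R^d$, and $Q=Q'\times(-\Lambda,\Lambda)$, where $\Lambda>1+\sup_{Q'\times J}|g|$. For small $\ep$, and $\zeta=(\xi,\tau)\in\R^d\times\R$ with $|\zeta|\le\ep^{1/3}$, put
\[
g_\zeta^\pm(x,t)=g(x+\xi,t+\tau)\mp|\zeta|^2/\ep,\qquad g^\ep=\max_\zeta g_\zeta^+,\qquad g_\ep=\min_\zeta g_\zeta^- .
\]
On $Q'\times J$ the extrema are attained where $|\zeta|\le C\sqrt\ep$. So $g^\ep$ is Lipschitz and semiconvex there, $g_\ep$ is Lipschitz and semiconcave, and both converge uniformly to $g$. By translation invariance, Step 3 applies to each $g^\pm_\zeta$.

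Let $P^\ep(t)$ be the upper semicontinuous envelope of $\sup_\zeta W_{g^+_\zeta(t)}$. It is locally bounded, subharmonic, and zero above $\Gamma_{g^\ep(t)}$. For a.e.\ $t_0$ and a.e.\ $x_0$, the function $g^\ep$ is twice differentiable at $(x_0,t_0)$, and Lemma \ref{lem:blowup} holds for $P^\ep(t_0)$ at the corresponding point $X_0$.

At such a point, a quadratic polynomial touches $g^\ep$ locally from above. It also touches $g^+_\zeta$, where $\zeta$ is a maximizer. Since $W_{g_\zeta^+(t_0)}\le P^\ep(t_0)$, \eqref{eq:ptsub} gives $V_{g^\ep}\le a(X_0)$. Now $a\,d\sigma\le\Delta P^\ep(t)$, and $\partial_t\chi_{\{y<g^\ep\}}=V_{g^\ep}\,d\sigma\,dt$. Hence
\begin{equation}\label{eq:supconv}
\partial_t\chi_{\{y<g^\ep\}}\le\Delta P^\ep\quad\text{in }\mathcal D'(Q\times J).
\end{equation}

\step{5} The inf convolution.

Let $P_\ep(t)$ be the largest subharmonic function in $Q$ that lies below $W_{g^-_\zeta(t)}$ for all $\zeta$. It is nonnegative and vanishes above $\Gamma_{g_\ep(t)}$. Below that graph every $W_{g_\zeta^-(t)}$ is harmonic, so $P_\ep(t)$ is harmonic there, by harmonic lifting.

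At each point $X_0$ of its graph, $g_\ep(t)$ is touched from above by a paraboloid of fixed opening. By (A3), $P_\ep(t)\le Cr$ on $B_{2r}(X_0)$, locally uniformly in $X_0$. By (A2), the measure $\Delta P_\ep(t)$ gives mass at most $Cr^d$ to $B_r(X_0)$. This measure is carried by the graph, so $\Delta P_\ep(t)=a\,d\sigma$.

We now argue as in Step 4, using \eqref{eq:ptsuper} and the second part of Lemma \ref{lem:blowup}. This gives $V_{g_\ep}\ge a$ a.e., and hence
\begin{equation}\label{eq:infconv}
\partial_t\chi_{\{y<g_\ep\}}\ge\Delta P_\ep\quad\text{in }\mathcal D'(Q\times J).
\end{equation}

\step{6} Passing to the limit.

Both $P^\ep$ and $P_\ep$ are nondecreasing in $t$ and bounded uniformly in $\ep$, and $P_\ep(t)\le W_{g(t)}\le P^\ep(t)$. Fix a small $\delta>0$. By monotonicity in $t$ and $y$, we have $\limsup_{\ep\to0}P^\ep(t)\le W_{g(t+\delta)}$ off $\Gamma_{g(t)}$. Also, for small $\ep$,
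\[
P_\ep(t)\ge\big(W_{g(t-\delta)}(\cdot+\delta e)-\delta\big)_+\quad\text{in }Q .
\]
Indeed, the right side is subharmonic, and its support in $\overline Q$ is a compact subset of $D_{g(t-\delta)}$. Near that set $W_{g(t-\delta)}$ is uniformly continuous, so the right side lies below every $W_{g^-_\zeta(t)}$.

The monotone map $t\mapsto W_{g(t)}\in L^1(Q)$ is continuous outside a countable set. Therefore $P^\ep$ and $P_\ep$ converge to $W_{g(t)}$ in $L^1(Q\times J)$. From \eqref{eq:supconv} and \eqref{eq:infconv} we conclude that
\begin{equation}\label{eq:dist}
\partial_t\chi_{\{y<g\}}=\Delta W_{g(t)}\quad\text{in }\mathcal D'(\R^N\times(0,T)).
\end{equation}
Since $g$ is continuous up to $t=0$, integration in time gives \eqref{eq:weak}.
\end{proof}

\subsection{Weak solutions are viscosity solutions}

\begin{proof}[Proof that (b) implies (a)]
Let a test function $\phi$ touch $g$ at $(x_0,t_0)$. Translate so that $X_0=(x_0,g(x_0,t_0))$ is the origin. Let $V=V_\phi(x_0,t_0)$ and $a=\partial_\nu W_{\phi(t_0)}(0)\in[0,\infty]$. For small $\tau>0$, put
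\[
U_\tau(X)=\tau^{-2}\big(u(t_0)-u(t_0-\tau)\big)(\tau X).
\]
Then $U_\tau\ge0$, $U_\tau(0)=0$, and $\Delta U_\tau$ is the indicator function of $\tau^{-1}(D_{g(t_0)}\setminus D_{g(t_0-\tau)})$. By Harnack's inequality, a subsequence converges in $C^1_\loc$ to a subharmonic function $U$ with $U(0)=0$. The sets $\tau^{-1}D_{\phi(t_0-\tau)}$ converge locally to $\{s>V\}$.

For $\lambda>0$, let $q_\lambda(s)$ be the $C^1$ function that vanishes for $s\le V-\lambda$ and has $q_\lambda''=\chi_{(V-\lambda,V)}$. Its slope for $s\ge V$ is $\lambda$.

\medskip\noindent\emph{Contact from above.} Suppose $V>a$, and choose $\lambda\in(a,V)$. Since $V>0$, $g(x_0,\cdot)$ is not constant on $[0,t_0]$. So $\{U_\tau>0\}=\tau^{-1}D_{g(t_0)}$. It follows that, for small $\tau$, $\Delta U_\tau=\chi_{\{U_\tau>0\}}$ on any given compact subset of $\{s<V\}$, and $0\in\partial\{U_\tau>0\}$. By (A4), $\Delta U=\chi_{\{U>0\}}$ in $\{s<V\}$, and $U$ does not vanish identically near $0$.

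For $t\le t_0$ we have $W_{g(t)}\le W_{\phi(t_0)}$, so $U\le as_+$. Thus $(U-q_\lambda)_+$ is bounded and vanishes on $\{s\le0\}$. It is subharmonic, since $\Delta U\ge q_\lambda''$ where $U>0$. By (A1), $U\le q_\lambda$. But $q_\lambda=0$ near $0$, a contradiction. So $V\le a$.

\medskip\noindent\emph{Contact from below.} Now $V\ge0$, because $g$ is nondecreasing in $t$, and $a<\infty$, because $W_{\phi(t_0)}\le W_{g(t_0)}$. Suppose $V<a$, and choose $\lambda\in(V,a)$. Then $W_{g(t_0)}\not\equiv0$. It follows that $W_{g(t)}\not\equiv0$ for some $t<t_0$, since otherwise $g(t_0)=g_0$ and $W_{g_0}\equiv0$. By Corollary \ref{cor:stab}, $W_{g(t_0-\tau)}\to W_{g(t_0)}$ locally uniformly in $D_{g(t_0)}$.

Let $c$ bound $|\partial_t\phi|$ near $(x_0,t_0)$, and fix a small $r$. In $\Omega=D_{\phi(t_0)}\cap B_r$, the function
\[
z_\tau=W_{\phi(t_0)}-W_{g(t_0-\tau)}(\cdot-c\tau e)
\]
is harmonic, and $\limsup z_\tau\le0$ on $\Gamma_{\phi(t_0)}$. Also $\sup_\Omega(z_\tau)_+\to0$, by the convergence just noted and because $W_{\phi(t_0)}$ is small near $\Gamma_{\phi(t_0)}$. By (A3), $z_\tau\le o(1)|X|$ in $\Omega$ as $\tau\to0$. Since $U_\tau(X)\ge\tau^{-1}W_{g(t_0-\tau)}(\tau X)$, we obtain $U\ge a(s-c)_+$.

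Thus $(q_\lambda-U)_+$ is bounded and vanishes on a half-space. It is subharmonic, since $\Delta U\le\chi_{\{s<V\}}$. By (A1), $U(0)\ge q_\lambda(0)>0$, a contradiction. So $V\ge a$.
\end{proof}

\section{Comparison, existence, and the proofs of the main theorems}\label{sec:main}

From now on, ``solution'' means viscosity solution or, equivalently, weak solution.

\subsection{The comparison result}

\begin{proposition}\label{prop:comp}
Let $g_1,g_2$ be solutions of $\partial_tg=H(g)$ on $[0,T)$ with $g_1(0)\le g_2(0)$. If $W_{g_2(t)}\not\equiv0$ for all $t>0$, then $g_1\le g_2$.
\end{proposition}

\begin{proof}
Let $t,\delta>0$ with $t+\delta<T$. By \eqref{eq:obst} and (A4), $z=t^{-1}(u_1(t)-u_2(t+\delta))_+$ is subharmonic. By monotonicity in time, $u_1(t)\le tW_{g_1(t)}$ and $u_2(t+\delta)\ge tW_{g_2(\delta)}$. So $z\le(W_{g_1(t)}-W_{g_2(\delta)})_+$, and Lemma \ref{lem:min}(ii) gives $z=0$. By \eqref{eq:obst}, $g_1(t)\le g_2(t+\delta)$. Let $\delta\to0$.
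\end{proof}

\subsection{Monotone solutions of the obstacle problem}
The argument in the next lemma goes back to Alt \cite{Alt}.

\begin{lemma}\label{lem:alt}
Let $\mathcal U$ be the region above a continuous graph. Let $u\ge0$ satisfy $\Delta u=\chi_{\{u>0\}}$ and $\partial_yu\le0$ in $\mathcal U$, and suppose that $u$ vanishes somewhere on each vertical line in $\mathcal U$. Let $B_r(X_0)\Subset\mathcal U$. Then there is $L$ such that
\[
|\nabla_x\tilde u|\le-L\,\partial_y\tilde u\quad\text{in }B_{r/2}(X_0)
\]
for $\tilde u=u$, and for every solution $\tilde u$ of the same equation that is close enough to $u$ in $C^1(\overline{B_r(X_0)})$. In particular, $\partial\{u>0\}\cap\mathcal U$ is locally the graph of an analytic function of $x$.
\end{lemma}

\begin{proof}
The function $\partial_yu\le0$ is harmonic in $\{u>0\}\cap\mathcal U$. If it vanished at a point of this set, it would vanish on the whole component. Then $u$ would be a positive constant on the upward ray from that point, contrary to our assumption. So $\partial_yu<0$ where $u>0$.

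Let $\kappa=r^2/(8N)$. The set $\overline{B_r(X_0)}\cap\{|\nabla u|+u\ge\kappa/2\}$ is a compact subset of $\{u>0\}$. So, for large $L$, we have $-L\partial_yu-|\nabla_xu|-u\ge-\kappa/2$ on $\overline{B_r(X_0)}$. If $\tilde u$ is close to $u$ and $\xi$ is a horizontal unit vector, it follows that
\[
h:=-L\partial_y\tilde u+\partial_\xi\tilde u-\tilde u>-\kappa\quad\text{on }\overline{B_r(X_0)}.
\]
Suppose $h(X_1)<0$ for some $X_1\in B_{r/2}(X_0)$. Then $\tilde u(X_1)>0$. The function $h+|X-X_1|^2/(2N)$ is harmonic in $\{\tilde u>0\}\cap B_{r/2}(X_1)$, nonnegative on the boundary of this set, and negative at $X_1$. This is impossible. So $h\ge0$ in $B_{r/2}(X_0)$ for every $\xi$, which gives the inequality. The last claim follows from (A5).
\end{proof}

\begin{corollary}\label{cor:cont}
Let $A=D_{g_0}$, with $g_0$ continuous. Let $u_n,u$ solve $(P_A)$ in $\R^N$ and be nonincreasing in $y$, with $u_n\to u$ locally uniformly. Define $g_n$ and $g$ by $D_{g_n}=A\cup\{u_n>0\}$ and $D_g=A\cup\{u>0\}$, and assume that $g$ is finite everywhere. If $x_n\to x$, then $g_n(x_n)\to g(x)$. In particular, $g$ is continuous.
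\end{corollary}

\begin{proof}
Clearly $\liminf g_n(x_n)\ge g(x)$. Suppose $g(x)<y<\limsup g_n(x_n)$. Then $(x,y)$ lies above $\Gamma_{g_0}$, and $u_n(x_n,y)>0$ along a subsequence. By the nondegeneracy in (A4), $(x,y)\in\partial\{u>0\}$. So $\partial\{u>0\}$ contains a vertical segment above $\Gamma_{g_0}$, which contradicts Lemma \ref{lem:alt}.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{prop:exist}
Let $g_0$ be continuous, with $\I^+(g_0)<\infty$. Then \eqref{eq:HS} has a solution on $[0,\infty)$, and it satisfies $W_{g(t)}\le C(t)\br X$ for all $t\ge0$.
\end{proposition}

\begin{proof}
Let $A=D_{g_0}$, and let $A_k=D_{g_0\wedge k}$ for integers $k\ge0$.

\step{1} Truncated problems.

The flat solution $\bar u_k(t)=\int_0^t\ell_{k+\tau}\,d\tau$ solves $(P_{\{y<k\}})$. Let $u_{k,R}(t)$ solve $(P_{A_k})$ in $B_R$, with boundary values $\bar u_k(t)$. By the comparison principle in (A4), $u_{k,R}\le\bar u_k$. For the same reason, $u_{k,R}$ is nonincreasing in $R$, and nondecreasing in $k$ and $t$. So $u_k(t)=\lim_Ru_{k,R}(t)$ solves $(P_{A_k})$ in $\R^N$.

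For $c>0$, the function $u_k(t)(\cdot+ce)$ solves the problem for the smaller set $A_k-ce$ and lies below $\bar u_k(t)$. So it lies below every $u_{k,R}(t)$, and therefore $\partial_yu_k\le0$. Define $g_k(t)\le k+t$ by $D_{g_k(t)}=A_k\cup\{u_k(t)>0\}$. By Corollary \ref{cor:cont}, $g_k(t)$ is continuous in $x$.

\step{2} We show that, with $C(t)$ independent of $k$,
\begin{equation}\label{eq:growth}
u_k(t)\le C(t)\br X .
\end{equation}
In this step $C$ denotes constants that depend only on $d$. Let $v=u_k(t)$. Let $\beta(\rho)\le1/2$ be the fraction of $\partial B_\rho$ lying in $\{v>0,\ y>0\}$, and put
\begin{align*}
E(r)&=\int_r^\infty\beta(\rho)\frac{d\rho}\rho=\frac1{|\Sph^{N-1}|}\int_{\{v>0,\,y>0\}\setminus B_r}\frac{dX}{|X|^N},\\
E_0(r)&=\frac1{|\Sph^{N-1}|}\int_{\{0<y<g_0\}\setminus B_r}\frac{dX}{|X|^N}.
\end{align*}
Both functions are finite and continuous for $r>0$, and tend to $0$ as $r\to\infty$. For $E$ this is because $v=0$ on $\{y\ge k+t\}$, and for $E_0$ it is because $\I^+(g_0)<\infty$.

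Apply Lemma \ref{lem:carleman} with $\alpha=1-2\beta$. Since $v\le t\ell_{k+t}$, we have $\limsup_{R\to\infty}F(R)/R^2\le Ct^2$. Suppose that $E(r)\le1/8$, and let $\rho\ge r$. Integrating the first inequality in \eqref{eq:carleman} from $\rho$ to $\infty$ gives
\[
F(\rho)\le Ct^2\rho^2\exp(4E(\rho))\le Ct^2\rho^2 .
\]
The second inequality, together with $\alpha^2\ge1-4\beta$, gives
\[
F(2\rho)\ge2m(\rho)\big(\log2-4E(\rho)\big)\ge m(\rho)/3 .
\]
So $m(\rho)\le Ct^2\rho^2$. As $v$ is subharmonic, we have shown:
\begin{equation}\label{eq:boot}
\text{if }E(r)\le1/8,\quad\text{then }\sup_{B_\rho}v\le Ct\rho\ \text{ for all }\rho\ge r .
\end{equation}
In that case (A2) gives $|(\{v>0\}\setminus A_k)\cap B_\rho|=\int_{B_\rho}\Delta v\le Ct\rho^{N-1}$ for $\rho\ge r$. Summing over dyadic annuli, we obtain
\[
E(r)\le E_0(r)+Ct/r .
\]
Choose $R_0$, independent of $k$, such that $E_0(R_0)+Ct/R_0\le1/16$. If $E(R_0)>1/8$, then $E(r)=1/8$ for some $r>R_0$, and the last estimate is violated at this $r$. So $E(R_0)\le1/8$, and \eqref{eq:boot} gives \eqref{eq:growth}.

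\step{3} The limit is a continuous graph.

By \eqref{eq:growth}, $u(t)=\lim_ku_k(t)$ solves $(P_A)$, is nonincreasing in $y$, and is at most $C(t)\br X$. Define $g(t)$ by $D_{g(t)}=A\cup\{u(t)>0\}$. Suppose that $u(t)(x,y)>0$ for some $y>r+\max_{|x'-x|\le r}g_0^+(x')$. By nondegeneracy and monotonicity in $y$,
\[
\frac{r^2}{2N}\le\sup_{B_r((x,y))}u(t)\le\sup_{|x'-x|\le r}u(t)(x',0)\le C(t)(1+|x|+r).
\]
This fails for large $r$. So $g(t)$ is finite, and it is continuous in $x$ by Corollary \ref{cor:cont}.

\step{4} We show that, for $0\le t_1<t_2$ and $\delta=t_2-t_1$,
\begin{equation}\label{eq:diffq}
\delta W_{g(t_1)}\le u(t_2)-u(t_1)\le\delta W_{g(t_2)} .
\end{equation}
The function $v_R=u_{k,R}(t_2)-u_{k,R}(t_1)$ is nonnegative and subharmonic in $B_R$. It is harmonic in $B_R\cap D_{g_k(t_1)}$ and vanishes on $\{y\ge k+t_2\}$. On $\partial B_R$ it lies between $\delta\ell_{k+t_1}$ and $\delta\ell_{k+t_2}$. Every $w\in\F_{g_k(t_1)}$ satisfies $w\le\ell_{k+t_1}$, so the maximum principle gives $\delta w\le v_R\le\delta\ell_{k+t_2}$. Letting $R\to\infty$ and using Proposition \ref{prop:basic}(iii), we get
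\begin{equation}\label{eq:diffqk}
\delta W_{g_k(t_1)}\le u_k(t_2)-u_k(t_1)\le\delta W_{g_k(t_2)} .
\end{equation}
Since $g_k\le g$, this gives the upper bound in \eqref{eq:diffq}.

For the lower bound, note that $u(t_2)-u(t_1)$ is harmonic in $D_{g(t_1)}$ and is at least $\delta W_{g_k(t_1)}$ for every $k$. If some $W_{g_k(t_1)}\not\equiv0$, the lower bound follows from Lemma \ref{lem:min}(i). Otherwise, \eqref{eq:diffqk} on $[0,t_1]$ shows that $u_k(t_1)=0$ for all $k$. Then $g_k(t_1)=g_0\wedge k$ and $g(t_1)=g_0$, so $W_{g(t_1)}\equiv0$, and there is nothing to prove.

\step{5} Conclusion.

By \eqref{eq:diffq}, $W_{g(t)}\le u(t+1)\le C(t+1)\br X$, and $u(t)=\int_0^tW_{g(\tau)}\,d\tau$. In particular $u$ is continuous in $(X,t)$. By Corollary \ref{cor:cont}, $g$ is continuous on $\R^d\times[0,\infty)$. So $g$ is a weak solution.
\end{proof}

\subsection{An example of non-uniqueness}

\begin{proposition}\label{prop:example}
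Let $g_0\in C^\infty(\R^d)\cap L^1(\R^d)$ be nonpositive, with $g_0=-j^2$ on $\{|x|=j\}$ for every integer $j\ge1$. Then $W_{g_0}\equiv0$, but the solution of Proposition \ref{prop:exist} has $u(t)\not\equiv0$ for all $t>0$.
\end{proposition}

Such a $g_0$ is obtained by adding thin bumps around the spheres $\{|x|=j\}$.

\begin{proof}
Let $w\in\F_{g_0}$, so that $w\le\ell_0$. On the cylinder $\{|x|<j,\ -j^2<y<0\}$, the function $w$ vanishes on the top and on the side, and is at most $j^2$ on the bottom. By the maximum principle, in this cylinder,
\[
w(x,y)\le\frac{j^2}{(\cos1)^d}\exp\Big(-\sqrt d\,\frac{y+j^2}{j}\Big)\prod_{i=1}^d\cos\frac{x_i}j .
\]
Letting $j\to\infty$ gives $w=0$. So $W_{g_0}\equiv0$.

Fix $t>0$. The set $Z=\{g_0\le y<0\}$ has finite measure, so its Green potential $\mathcal G$ in the half-space $\{y<t\}$ is finite. In this half-space,
\[
\Delta(\bar u_0(t)-\mathcal G)=\chi_{\{y>0\}}+\chi_Z\ge\Delta u_{0,R}(t)\quad\text{in }B_R .
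\]
The maximum principle in $B_R\cap\{y<t\}$ gives $u_{0,R}(t)\ge\bar u_0(t)-\mathcal G$. Hence $u(t)\ge\bar u_0(t)-\mathcal G$. A Green potential cannot dominate a positive subharmonic function, so $u(t)\not\equiv0$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:UC} and \ref{thm:reg}}
Throughout, $g=f+t$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (i) is Proposition \ref{prop:exist}. By Proposition \ref{prop:comp}, two undelayed solutions agree. If $W_{f_0}\not\equiv0$, then every solution is undelayed, because $W_{g(t)}\ge W_{g_0}$. If $f_0$ is bounded below, then $W_{f_0}\ge\ell_{\inf f_0}$. This proves (ii).

For (iii), let $g$ be a solution that is not constant in time, and let $\theta=\inf\{t:W_{g(t)}\not\equiv0\}$. By \eqref{eq:weak}, $g=g_0$ on $[0,\theta]$, and $g(\theta+\cdot)$ is an undelayed solution with the same data. This is the stated form. For the datum of Proposition \ref{prop:example}, the constructed solution $\bar g$ is undelayed, and $\bar g(t)\ne g_0$ for $t>0$. Since $W_{g_0}\equiv0$, the functions $\bar g((t-\theta)_+)$ are weak solutions, and they are distinct.

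For (iv), it is enough by (iii) to treat undelayed solutions. If $\omega$ is a modulus of continuity of $f_0$, apply Proposition \ref{prop:comp} to $g(x+\xi,t)$ and $g(x,t)+\omega(|\xi|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:UC}]
If $\I^-(f_0)<\infty$, then $W_{f_0}\not\equiv0$ by Proposition \ref{prop:burdzy}(i). So (i) follows from Theorem \ref{thm:main}. If moreover a solution exists, then $W_{f_0}<\infty$, and Proposition \ref{prop:burdzy}(ii) gives $\I^+(f_0)<\infty$. This proves (ii).

Now let $\I^-(f_0)=\infty$. Then $W_{f_0}\equiv0$, so $f_0-t$ is a solution. If there is another solution, then there is an undelayed solution $g$. Fix $t>0$. By Theorem \ref{thm:main}(iv), $g(t)$ is uniformly continuous, so $\I^\pm(g(t))<\infty$ by Proposition \ref{prop:burdzy}. Proposition \ref{prop:exist}, with datum $g(t)$, shows that $W_{g(t)}\le C\br X$. Hence $u(t)\le C\br X$.

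By (A2), $|(D_{g(t)}\setminus D_{g_0})\cap B_\rho|\le C\rho^{N-1}$ for $\rho\ge1$. So $\br X^{-N}$ is integrable over $D_{g(t)}\setminus D_{g_0}$. Both $g_0$ and $g(t)$ are $O(\br x)$, and it follows that $\I^+(g(t)-g_0)<\infty$. Thus $\I^-(g_0)<\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
(i) We know that $g\ge g_0$. Suppose $g(x_0,t_0)>g_0(x_0)$. As $t\to t_0$, $u(t)\to u(t_0)$ in $C^1_\loc$. By \eqref{eq:obst}, Lemma \ref{lem:alt} and (A5), for $t$ near $t_0$ the functions $g(t)$ are analytic and uniformly $C^{1,\gamma}$ in a fixed neighborhood of $x_0$, for some $\gamma>0$.

For such $t$ we have $W_{g(t)}\not\equiv0$, so $W_{g(t)}$ is continuous in $t$ by Corollary \ref{cor:stab}. Boundary Schauder estimates then show that $H(g(t),x)$ is continuous near $(x_0,t_0)$. Near that point,
\begin{equation}\label{eq:riesz}
\Delta W_{g(t)}=\partial_\nu W_{g(t)}\,d\sigma=H(g(t),x)\,dx\quad\text{as measures on }\Gamma_{g(t)} .
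\end{equation}
Test \eqref{eq:dist} with $\varphi(x,t)\eta(y)$, where $\eta=1$ on the relevant range of $g$. This gives $\partial_tg=H(g)$ in the sense of distributions. The right side is continuous, so $g$ is $C^1$ and the equation holds classically.

If $f_0$ is bounded, comparison with flat solutions gives $\inf f_0\le f\le\sup f_0$. So $f>f_0-t$ when $t>\osc f_0$.

(ii) Let $t>0$. By the bounds just obtained, $u(t)+ty$ is bounded and harmonic in $\{y<\inf f_0\}$. So $u(t)$ solves $(P_A)$, and $\nabla u(t)\to-te$ as $y\to-\infty$. This is the obstacle problem whose unique solution defines the semi-flow of \cite{AK}, through the relation $\{u(t)>0\}=D_{f(t)+t}$. That relation holds for our $f$.

(iii) By Theorem \ref{thm:main}(iv), the functions $g(t)$ are uniformly Lipschitz. For $t\le T'<T$ we have $W_{g(t)}\le W_{g(T')}$. So (A7) gives \eqref{eq:riesz}, with $H(g(t),\cdot)$ bounded in $L^2_\loc$ uniformly for $t\le T'$. As in (i), $\partial_tg=H(g)$.
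\end{proof}

\section{Further discussion of related results}\label{sec:further}

\subsection{Domains that are not graphs}
The initial domains in \cite{AK} are open sets $A$ with $\{y<-C\}\subset A\subset\{y<C\}$. By comparison, the corresponding solution $u$ of $(P_A)$ at time $t$ lies between the flat solutions $\bar u_{-C}(t)$ and $\bar u_C(t)$. Lemma \ref{lem:alt} gives the constant conjectured there.

\begin{corollary}\label{cor:kappa}
Let $A$ be as above, and let $u$ solve $(P_A)$ with $\bar u_{-C}(t)\le u\le\bar u_C(t)$. If $t>2C$, then $\{u>0\}$ is the subgraph of a real analytic function.
\end{corollary}

\begin{proof}
We have $u>0$ on $\{y\le C\}$ and $u=0$ on $\{y\ge C+t\}$. Let $\lambda\ge C$. In $\{y>\lambda\}$, the function $(u(x,y)-u(x,2\lambda-y))_+$ is bounded and vanishes on the boundary. It is subharmonic, because $\Delta u(x,y)=1$ where it is positive, while $\Delta u\le1$ everywhere. By (A1) it is zero, so $\partial_yu(x,\lambda)\le0$. Now apply Lemma \ref{lem:alt} with $\mathcal U=\{y>C\}$.
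\end{proof}

\subsection{An exact criterion for data bounded below}
After adding a constant, we may assume that such data are nonnegative.

\begin{proposition}\label{prop:exact}
Let $f_0\ge0$ be continuous. Then \eqref{eq:Muskat} has a solution on $[0,T)$ if and only if, for each $t<T$, there is a continuous function $v\ge t\ell_0$ on $\R^N$ with $\Delta v\le\chi_{\{y\ge f_0\}}$.
\end{proposition}

\begin{proof}
If a solution exists, take $v=u(t)$. Conversely, given $v$, the function $(u_k(t)-v)_+$ is subharmonic, bounded, and zero for large $y$. So $u_k(t)\le v$ by (A1).

The function $u_k(t)$ is nonnegative and harmonic in $\{y<0\}$. By Harnack's inequality for the half-space, $u_k(t)(x,-R)\le CR\,v(0,-1)$ when $|x|\le R$ and $R\ge1$. Monotonicity in $y$ then gives \eqref{eq:growth}. The proof of Proposition \ref{prop:exist} used $\I^+(g_0)<\infty$ only to obtain \eqref{eq:growth}. So it applies on $[0,T)$, with $t+1$ in Step 5 replaced by any time in $(t,T)$.
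\end{proof}

\appendix

\section{Background results}

For (A1)--(A3), see \cite{AG}, \cite[Section 3.2]{Hor} and \cite{GT}. For (A4), see \cite{PSU}.

\begin{enumerate}[({A}1)]
\item A subharmonic function in a half-space that is bounded above, and has $\limsup\le0$ at every boundary point, is nonpositive. In particular, a bounded nonnegative subharmonic function on $\R^N$ that vanishes on a half-space is zero.

\item If $w\ge0$ is subharmonic, then $\int_{B_r}\Delta w\le Cr^{N-2}\sup_{B_{2r}}w$. A sequence $w_n$ of such functions that is bounded in $L^1_\loc$ has a subsequence converging in $L^1_\loc$ to a subharmonic function $w$. The convergence is locally uniform on open sets where the $w_n$ are harmonic. For $K$ compact and $\psi$ continuous, $\limsup_n\sup_K(w_n-\psi)\le\sup_K(w-\psi)$ along the subsequence (Hartogs' lemma).

\item A nonnegative subharmonic function that vanishes on an open truncated cone is continuous, and zero, at the vertex. Next, let $\psi$ be $C^{1,\gamma}$ near $x_0$, and let $X_0=(x_0,\psi(x_0))$. There are $C$ and $r_0$, depending only on $d$, $\gamma$ and the local $C^{1,\gamma}$ bound for $\psi$, with the following property. If $r\le r_0$, $\mu\ge0$, and $z\le\mu$ is subharmonic in $D_\psi\cap B_r(X_0)$ with $\limsup z\le0$ on $\Gamma_\psi$, then $z(X)\le C\mu|X-X_0|/r$. For constant $\psi$ this holds for all $r$.

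\item Solutions of $(P_A)$ lie in $W^{2,q}_\loc$ for all $q<\infty$. Locally bounded families of solutions are precompact in $C^1_\loc$, and their limits are solutions. In a ball, $(P_A)$ has a solution, continuous up to the boundary, for any nonnegative Lipschitz boundary data. If $u_i$ solves $(P_{A_i})$ and $A_1\subset A_2$, then $\Delta u_1\ge\Delta u_2$ on $\{u_1>u_2\}$. So $(u_1-u_2)_+$ is subharmonic, which gives comparison in balls. Finally, if $X\in\overline{\{u>0\}}$ and $B_r(X)\cap A=\emptyset$, then $\sup_{B_r(X)}u\ge r^2/(2N)$.

\item Let $u\ge0$ satisfy $\Delta u=\chi_{\{u>0\}}$ and $|\nabla_xu|\le-L\partial_yu$ in $B_r(X_0)$, with $X_0\in\partial\{u>0\}$. Then, in $B_{cr}(X_0)$, the set $\{u>0\}$ is the subgraph of a real analytic function whose gradient has $C^{0,\gamma}$ norm at most $C$. Here $c,\gamma,C$ depend only on $d,L,r$. See \cite{Caf,AC,KN} and \cite[Chapter 6]{PSU}.

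\item (Friedland--Hayman \cite{FH}.) Let $v\ge0$ be Lipschitz on $\Sph^{N-1}$, and let $S$ be the normalized measure of $\{v>0\}$. Then $\int|\nabla_\theta v|^2\ge\alpha(\alpha+N-2)\int v^2$ whenever $0\le\alpha\le2(1-S)$.

\item (Dahlberg \cite{Dah}, Jerison--Kenig \cite{JK}.) Let $\Gamma$ be an $L$-Lipschitz graph through $0$. Let $w\ge0$ be continuous in $B_2$, harmonic below $\Gamma$, and zero above $\Gamma$. Then $\nabla w$ has nontangential limits a.e.\ on $\Gamma$, $\Delta w=\partial_\nu w\,d\sigma$, and $\|\partial_\nu w\|_{L^2(\Gamma\cap B_1)}\le C(d,L)\sup_{B_2}w$.
\end{enumerate}

\end{document}
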